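\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nn}{\mathfrak{n}}
\DeclareMathOperator{\len}{len}

\title{Near-Linear Bounds for the Solubility of Additive Forms over Arbitrary $p$-adic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$ with residue field of order $q$, and let $\Gamma^*(d,K)$ be the least number of variables that forces an additive form of degree $d$ over $K$ to have a nontrivial zero. We prove that $\Gamma^*(d,K)\ll d(\log d)^7$ whenever $q-1\nmid d$. If $q-1\mid d$ and $p^\tau\,\|\,d$, we prove that $\Gamma^*(d,K)\ll dp^{\tau+1}(\log d)^4$, and that this is sharp up to a power of $\log d$ for every tamely ramified $K$. All constants are absolute. Hence no finite extension of $\Q_p$ requires more variables than $\Q_p$ itself, apart from a power of $\log d$, and for almost all degrees $d^{1+o(1)}$ variables suffice over every $p$-adic field. The results extend to systems of $r$ forms, with near-linear dependence on $r$.
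\end{abstract}

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, let $d\ge2$, and consider the equation
\begin{equation}\label{eq}
a_1x_1^d+a_2x_2^d+\cdots+a_sx_s^d=0 .
\end{equation}
For $a_i\in K$ the left side is an \textit{additive form}. We allow $a_i\in K^r$, so that (\ref{eq}) is a system of $r$ additive equations. Write $\Gamma_r^*(d,K)$ for the least $s$ such that (\ref{eq}) always has a nonzero solution in $K^s$, and put $\Gamma^*=\Gamma_1^*$.

Artin's conjecture, restricted to additive forms, is the inequality $\Gamma^*(d,K)\le d^2+1$. Davenport and Lewis \cite{DL} proved it for $K=\Q_p$, where it is an equality for $d=p-1$. Leep and Sordo Vieira \cite{LSV} proved it for unramified $K$ with $p$ odd, and Miranda, Godinho and Knapp \cite{MGK} for quadratic extensions of $\Q_2$ when $d$ is not a power of $2$. The best published bound we know of that is valid for all $K$ is Skinner's estimate $\Gamma_r^*(d,K)\ll r^2d^2$ \cite{Sk}.

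The true size of $\Gamma^*(d,K)$ can be much smaller than $d^2$. Over $\Q_p$, Chowla and Shimura \cite{CS} showed that it is $O(d\log d)$ for odd $d$, and Dodson \cite{Do} saved a power of $d$ when $p-1\nmid d$. Over ramified extensions, with $p\mid d$, results of this kind have concerned special degrees. Duncan and Leep \cite{DuL} showed that for $d=2m$, with $m\ge3$ odd, $\Gamma^*(d,K)$ equals $\frac32d$ or $d+1$ over each ramified quadratic extension of $\Q_2$. For the same degrees and an arbitrary totally ramified extension of $\Q_2$, Duncan \cite{Du} obtained the bound $d^2/4+3d+1$. For the related local Waring problem, in which all coefficients equal $1$, bounds independent of $K$ go back to Ramanujam \cite{Ra}, and Davidson \cite{Da} has recently obtained $O(d\log d)$.

We show that near-linear growth is the rule for all degrees and all fields, and that it can fail only under one divisibility condition. Throughout, $q$ is the order of the residue field of $K$, $e$ is the ramification index, $e_p$ is the largest power of $p$ dividing $e$, and
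$$d=p^\tau m,\quad p\nmid m,\qquad L=\log(2rd).$$
All implied constants are absolute.

\begin{theorem}\label{main}
Let $K$ be any finite extension of $\Q_p$, and let $d\ge2$ and $r\ge1$.
\begin{itemize}
\item If $q-1\nmid d$, then $\;rd<\Gamma_r^*(d,K)\ll rd\,L^7$.
\item If $q-1\mid d$, then
$$rd\,\max\Big(p,\frac{p^{\tau+1}}{e_p}\Big)L^{-2}\ \ll\ \Gamma_r^*(d,K)\ \ll\ rd\,p^{\tau+1}L^4 .$$
\end{itemize}
\end{theorem}

The second upper bound is a case of a more precise statement. Let $s_d(K)$ be the $d$th level of $K$, that is, the least number of $d$th powers in $K$ whose sum is $-1$.

\begin{theorem}\label{level}
For all $K$, $d$ and $r$ we have $\Gamma_r^*(d,K)\ll s_d(K)\,rd\,L^4$. In particular, $\Gamma_r^*(d,K)\ll rd\,L^4$ for every odd $d$.
\end{theorem}

\begin{corollary}\label{cor}~
\begin{enumerate}
\item Every finite extension $K$ of $\Q_p$ satisfies $\Gamma_r^*(d,K)\ll\Gamma_r^*(d,\Q_p)\,L^7$.
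\item Let $P(d)$ be the largest value of $p^{\tau+1}$ over the primes $p$ with $p-1\mid d$. As $K$ ranges over the finite extensions of all the fields $\Q_p$,
$$dP(d)(\log d)^{-2}\ll\max_K\Gamma^*(d,K)\ll dP(d)(\log d)^7 .$$
\item For all $d$ outside a set of density zero, $\max_K\Gamma^*(d,K)\ll d(\log d)^7$.
\end{enumerate}
\end{corollary}

Theorem \ref{main} determines $\Gamma_r^*(d,K)$ up to a power of $L$, except when $q-1\mid d$ and $p$ divides both $d$ and $e$. In that case a further gap of a factor at most $e_p$ remains, which we do not close. We also make no claim that the powers of $L$ are optimal, although some logarithm is necessary.

The usual form of Hensel's Lemma requires a solution modulo a power of the uniformizer that grows with $e$. We replace it by Lemma \ref{lift}, in which the required precision does not depend on $e$. In exchange, we need $\tau+1$ disjoint approximate zeros whose coefficients generate one and the same module. That module is found by maximizing a suitable function, a step which takes the place of the normalization in \cite{DL}. The approximate zeros come from character sums in Section 4 and from disjoint subsets with equal sums in Section 5.

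\section{Preliminaries}

Let $\OO$ be the ring of integers of $K$, $\pi$ a uniformizer, and $v$ the valuation with $v(\pi)=1$. Let $\OO_0$ be the ring of integers of the maximal unramified subfield, so that $\OO=\OO_0[\pi]$. Put $\gamma=\tau+1$ if $p$ is odd and $\gamma=\tau+2$ if $p=2$. The $p$-adic logarithm and exponential show that every element of $1+p^\gamma\OO_0$ is a $d$th power. Adding $p^\gamma-1$ ones to $1-p^\gamma$ therefore gives
\begin{equation}\label{levelbound}
s_d(K)<p^\gamma .
\end{equation}
Note that $\tau+1\le\gamma\ll L$.

In proving upper bounds we may assume that $a_i\in\OO^r\setminus\{0\}$ for all $i$. Set
$$T=\pi^d,\qquad \theta=T^{\tau+1}.$$
For a positive integer $N$, which will tend to infinity, let
$$G=(\OO/\theta^N\OO)^r,\qquad \Omega=\{1,\ldots,s\}\times\{0,\ldots,N-1\}.$$
We call $\omega=(i,h)\in\Omega$ the \textit{copy} of $x_i$ at \textit{depth} $h$, and attach to it the coefficient $b_\omega=\theta^ha_i\in G$.

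Fix the ring of integers $\Lambda\subseteq\OO_0$ of some unramified subfield of $K$, and put
$$n=rd(\tau+1)[\OO_0:\Lambda],$$
where $[\OO_0:\Lambda]$ is the rank of $\OO_0$ over $\Lambda$. We write $\len$ for length over $\Lambda$, so $\len G=nN$. For $E\subseteq\Omega$, let $W(E)$ be the $\Lambda[\theta]$-submodule of $G$ generated by the $b_\omega$ with $\omega\in E$. With $W=W(E)$, define
$$V(E)=W/(pW+\theta W),\qquad E^\circ=\{\omega\in E: b_\omega\notin\theta W\}.$$
The kernel and cokernel of $\theta$ on $W$ have the same length, and the kernel of $\theta$ on $G$ has length $n$. Hence $V(E)$ is a vector space of dimension at most $n$ over $\Lambda/p\Lambda$. If $E$ contains two copies of one variable, the coefficient of the deeper copy lies in $\theta W$. Thus $E^\circ$ \textit{contains at most one copy of each variable}.

A subset of $E$ is \textit{spanning} if its coefficients span $V(E)$. By Nakayama's Lemma they then generate $W$ over $\Lambda[\theta]$, and they generate $W/\theta W$ over $\Lambda$.

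We quote four known results. The first is due to Edmonds \cite{Ed}. Partitions into bases were used for additive systems by Low, Pitman and Wolff \cite{LPW}.

\begin{lemma}\label{edmonds}
Let $(v_\omega)_{\omega\in E}$ be a finite family spanning a vector space, and let $g$ be a positive integer. Suppose that for every $J\subseteq E$, the span of the $v_\omega$ with $\omega\notin J$ has codimension at most $|J|/g$. Then $E$ has $g$ disjoint subsets, each of which indexes a basis.
\end{lemma}

The second comes from the work of Alweiss, Lovett, Wu and Zhang \cite{ALWZ} and of Frankston, Kahn, Narayanan and Park \cite{FKNP}. For this formulation see Theorem 1.2 of \cite{MNSZ}.

\begin{lemma}[Spread Lemma]\label{spread}
There is an absolute constant $C_0\ge1$ with the following property. Let $k\ge2$ and $0<z<1$. Let $P$ be a random subset of a finite set $X$ with $|P|\le k$ and $\Pr(J\subseteq P)\le z^{|J|}$ for all $J\subseteq X$. Select each element of $X$ independently with probability $\rho\ge C_0z\log k$. Then, with probability at least $1/2$, the selected set contains a possible value of $P$.
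\end{lemma}

The third is a special case of the Weil bound for Galois rings, proved by Kumar, Helleseth and Calderbank \cite{KHC}.

\begin{lemma}\label{weil}
If $\chi$ is a nontrivial additive character of $\OO_0/p^\gamma\OO_0$, then
$$\Big|\sum_{x\in\OO_0,\ x^q=x}\chi(x^m)\Big|\le(mp^{\gamma-1}-1)\sqrt q .$$
\end{lemma}

The fourth combines theorems of Breuillard and Varj\'u and of Dobrowolski.

\begin{lemma}\label{entropy}
Let $D\ge3$, and let $\alpha$ be a nonzero algebraic integer of degree less than $D$ which is not a root of unity. If $\epsilon_0,\ldots,\epsilon_{D-1}$ are independent uniform signs, then the Shannon entropy $H_D$ of $\sum_k\epsilon_k\alpha^k$ satisfies $H_D\gg D/(\log D)^3$.
\end{lemma}
\begin{proof}
By subadditivity, $H_D/D\ge\lim_kH_k/k$. By \cite{BV}, the limit is $\gg\min(1,\log M(\alpha))$, where $M(\alpha)$ is the Mahler measure. By \cite{Dob}, $\log M(\alpha)\gg(\log D)^{-3}$.
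\end{proof}

\section{General Lemmas}

For $0\le j\le\tau$ and $i\ge0$, put
$$\mu(j,i)=p^j\pi^{\,ip^{\tau-j}} .$$
Let $\nn$ be the $\OO_0$-span of the $\mu(j,i)$ with $i\ge1$, and let $A=\OO_0+\nn$. Like all $\OO_0$-submodules of $\OO$, these sets are closed. The identity
\begin{equation}\label{product}
\mu(j,i)\mu(j',i')=p^{j'}\mu(j,\,i+p^{j-j'}i')\qquad(j'\le j)
\end{equation}
shows that $A$ is a ring and $\nn$ is an ideal of $A$. Since $T=\mu(0,m)$, we have $\Lambda[\theta]\subseteq A$. For $\zeta\in\OO_0$ and $c\ge1$, the binomial theorem gives
\begin{equation}\label{binomial}
(1+\zeta\pi^c)^{p^\tau}-1=\sum_{l=0}^{\tau}\ \sum_{\substack{1\le k\le p^l\\ p\nmid k}}\varepsilon_{l,k}\,\zeta^{kp^{\tau-l}}\mu(l,ck),
\end{equation}
where $\varepsilon_{l,k}=p^{-l}\binom{p^\tau}{kp^{\tau-l}}$ is a unit of $\Z_p$. Every $u\in1+\pi\OO$ is a convergent product of factors $1+\zeta\pi^c$, so
\begin{equation}\label{units}
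u^{p^\tau}\in1+\nn\qquad(u\in1+\pi\OO).
\end{equation}
It follows that $A$ contains the $d$th power of every element of $\OO$.

\begin{lemma}[Lifting Lemma]\label{lift}
Let $M$ be an $A$-submodule of $G$. Let $I_0,\ldots,I_\tau$ be disjoint subsets of $\Omega$ such that, for each $j$, the $b_\omega$ with $\omega\in I_j$ generate $M$. Then every element of $\theta M$ can be written as
$$\sum_{j=0}^\tau T^{\tau-j}\sum_{\omega\in I_j}(u_\omega^d-1)b_\omega\qquad\text{with } u_\omega\in1+\pi\OO .$$
\end{lemma}
\begin{proof}
The $m$th power map is a bijection of $1+\pi\OO$, so we may replace $u_\omega^d$ by $u_\omega^{p^\tau}$. We will construct a filtration in which, for the variables in $I_j$, the leading term of (\ref{binomial}) is the one with $l=j$ and $k=1$.

Put $\alpha_j=m(\tau-j)$, so that $T^{\tau-j}=\mu(0,\alpha_j)$. Define
$$c_0=\alpha_0,\qquad c_{j+1}=c_j+(p^{j+1}-p^j)(\alpha_j-m/2)\quad(0\le j<\tau),$$
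and give the pair $(j,i)$ the \textit{weight} $w(j,i)=i-c_j\in\frac12\Z$. We need three facts.
\begin{enumerate}
\item[(i)] $c_j\ge p^j\alpha_j\ge0$. This follows by induction from $\alpha_j-m/2\ge\alpha_{j+1}$.
\item[(ii)] If $j<\tau$ and $w(j,i)>0$, then $w(j+1,pi)>w(j,i)$. Indeed, the difference is $(p-1)(i-p^j(\alpha_j-m/2))$, which is positive by (i).
\item[(iii)] For fixed $j$, the function $l\mapsto p^l\alpha_j-c_l$ has a strict minimum at $l=j$. Indeed, its increment from $l$ to $l+1$ is $(p^{l+1}-p^l)\,m\,(l-j+\frac12)$.
\end{enumerate}

For positive $\nu\in\frac12\Z$, let $F_\nu$ be the $\OO_0$-span of the $\mu(j,i)$ with $w(j,i)\ge\nu$, and put $F_\nu^+=F_{\nu+1/2}$. We claim that
\begin{equation}\label{raise}
pF_\nu+\nn F_\nu\subseteq F_\nu^+ .
\end{equation}
Let $w(j,i)\ge\nu$. If $j<\tau$, then $p\mu(j,i)=\mu(j+1,pi)$ lies in $F_\nu^+$ by (ii). If $j=\tau$, then $p\mu(j,i)$ lies in $p^\tau\pi^{i+1}\OO$, which is spanned by the $\mu(\tau,i')$ with $i'>i$. Now multiply $\mu(j,i)$ by $\mu(j',i')$, where $i'\ge1$. If $j'\le j$, the product lies in $F_\nu^+$ by (\ref{product}). If $j'>j$, the product is $p^j\mu(j',p^{j'-j}i+i')$, which lies in $F_\nu^+$ by repeated use of (ii). This proves (\ref{raise}).

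Start with all $u_\omega=1$, and call the target minus the displayed sum the \textit{error}. Since $\theta=\mu(0,m(\tau+1))\in F_m$, the initial error lies in $F_mM$. Suppose that at some stage the error lies in $F_\nu M$. By (\ref{raise}) and the hypothesis on the $I_j$, it is congruent modulo $F_\nu^+M$ to
$$\sum_{j:\ \nu+c_j\in\Z}\ \sum_{\omega\in I_j}\lambda_\omega\,\mu(j,\nu+c_j)\,b_\omega$$
for some $\lambda_\omega\in\OO_0$, which matter only modulo $p$.

For each $j$ and $\omega$ in this sum, multiply $u_\omega$ by $1+\zeta_\omega\pi^c$, where $\zeta_\omega\in\OO_0$ and $c=\nu+c_j-p^j\alpha_j$. By (i), $c$ is a positive integer. We have
$$T^{\tau-j}\mu(l,ck)=\mu(l,\,ck+p^l\alpha_j).$$
By (iii), the pair on the right has weight $\nu$ if $(l,k)=(j,1)$, and larger weight otherwise. By (\ref{binomial}), (\ref{units}) and (\ref{raise}), the term belonging to $\omega$ therefore changes by
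$$\varepsilon_{j,1}\,\zeta_\omega^{p^{\tau-j}}\mu(j,\nu+c_j)\,b_\omega\pmod{F_\nu^+M}.$$
The residue field is perfect, so we can choose $\zeta_\omega$ with $\varepsilon_{j,1}\zeta_\omega^{p^{\tau-j}}\equiv\lambda_\omega\pmod p$. The new error lies in $F_\nu^+M$.

All elements of $F_\nu$ have valuation at least $\nu$. Hence $F_\nu M=0$ for large $\nu$, and the error vanishes after finitely many steps.
\end{proof}

An \textit{approximate zero on} $E\subseteq\Omega$ is a family $(y_\omega)_{\omega\in E^\circ}$ of elements of $\OO$ such that the set $\{\omega:y_\omega=1\}$ is spanning and
$$\sum_{\omega\in E^\circ}y_\omega^d\,b_\omega\in\theta AW(E).$$

\begin{lemma}\label{criterion}
Suppose that for every $N$ there is a set $E\subseteq\Omega$ with $|E|\ge N$ on which there are $\tau+1$ approximate zeros with pairwise disjoint supports. Then (\ref{eq}) has a nontrivial solution.
\end{lemma}
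\begin{proof}
Fix a positive integer $c$ such that no $a_i$ lies in $\theta^c\OO^r$, and let $N\ge cs$. Call the approximate zeros $y^{(0)},\ldots,y^{(\tau)}$, and put
$$I_j=\{\omega:y^{(j)}_\omega=1\},\qquad y=\sum_{j=0}^\tau\pi^{\tau-j}y^{(j)},\qquad M=AW(E).$$
Then $\sum y_\omega^db_\omega\in\theta M$. By Lemma \ref{lift}, after multiplying some of the $y_\omega$ by units, this sum is $0$ in $G$. Set $x_i=\pi^{(\tau+1)h}y_{(i,h)}$ if $x_i$ has a copy $(i,h)$ in $E^\circ$, and $x_i=0$ otherwise. Then
$$\sum_i a_ix_i^d\equiv0\pmod{\theta^N}.$$

Since $|E|\ge N$, some $(i,h)\in E$ has $h\le N-N/s$. Its coefficient is nonzero in $G$, so $I_\tau$ is not empty. Let $h_0$ be the least depth occurring in $I_\tau$. Then $W(E)\subseteq\theta^{h_0}G$, so $\theta^ha_i\in\theta^{h_0}\OO^r$ and $h_0<h+c$. The variable belonging to a copy in $I_\tau$ of depth $h_0$ has a $d$th power of valuation $v(\theta^{h_0})$. Dividing $(x_1,\ldots,x_s)$ by the largest possible power of $\pi$ therefore gives a primitive solution modulo $\theta^{N-h_0}$, and $N-h_0>N/s-c$. Let $N\to\infty$. The primitive vectors form a compact set, so (\ref{eq}) has a primitive solution.
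\end{proof}

For a positive integer $g$, call $E$ \textit{$g$-dense} if
$$|J|\ge g\,\big(\len W(E)-\len W(E\setminus J)\big)\qquad\text{for all }J\subseteq E .$$

\begin{lemma}\label{bases}
If $E$ is $g$-dense, then $E^\circ$ has $g$ disjoint spanning subsets, each of size at most $n$.
\end{lemma}
\begin{proof}
The codimension in $V(E)$ of the span of $E\setminus J$ is at most the length of $W(E)/W(E\setminus J)$. Lemma \ref{edmonds} gives $g$ disjoint bases. Their members are nonzero in $V(E)$, and so belong to $E^\circ$.
\end{proof}

\begin{lemma}\label{amgm}
Let $B_1,\ldots,B_g$ be disjoint sets of size at most $n$. Suppose that each element $\xi$ of a finite set $X$ has coordinates $\xi_\omega\in Y$ for $\omega\in\bigcup_k B_k$, and that for each $k$ the coordinates indexed by $B_k$ determine $\xi$. If $f:Y\to[0,\infty)$ satisfies $\sum_{y}f(y)^g\le1+\frac1{4n}$, then
$$\sum_{\xi\in X}\ \prod_{k=1}^g\ \prod_{\omega\in B_k}f(\xi_\omega)<\frac32 .$$
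\end{lemma}
\begin{proof}
By the inequality of arithmetic and geometric means, the sum is at most
$$\frac1g\sum_{k=1}^g\ \sum_{\xi\in X}\ \prod_{\omega\in B_k}f(\xi_\omega)^g\le\Big(1+\frac1{4n}\Big)^n<\frac32 .\qedhere$$
\end{proof}

\section{Lemmas Regarding Large Groups of Powers}

The Fourier argument in the next lemma is of the kind used for additive bases by Alon, Linial and Meshulam \cite{ALM}.

\begin{lemma}\label{fourier}
Let $H$ be a finite subgroup of $\Lambda^\times$ consisting of $d$th powers in $K$, and put $R=|\Lambda/p^\gamma\Lambda|$. Suppose that
$$\Big|\sum_{h\in H}\chi(h)\Big|\le\beta|H|$$
for every nontrivial additive character $\chi$ of $\Lambda/p^\gamma\Lambda$. If $g$ is a positive integer with $4nR\beta^g\le1$, then
$$\Gamma_r^*(d,K)\le n(g+1)(\tau+1)+1 .$$
\end{lemma}
\begin{proof}
Let $g'=(g+1)(\tau+1)$ and $s=ng'+1$. Choose $E\subseteq\Omega$ to maximize $|E|-g'\len W(E)$, and put $W=W(E)$. Comparison with $\Omega$ gives $|E|\ge N$, and comparison with the sets $E\setminus J$ shows that $E$ is $g'$-dense. By Lemmas \ref{criterion} and \ref{bases}, it suffices to construct an approximate zero supported in the union of any $g+1$ disjoint spanning sets $I,B_1,\ldots,B_g\subseteq E^\circ$ of size at most $n$.

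Let $U$ be the product of a uniform element of $H$ and an independent Haar-uniform element of $1+p^\gamma\Lambda$. Every value of $U$ is the $d$th power of a unit. For a continuous additive character $\chi$ of $\Lambda$, put $f(\chi)=|\mathbb E\chi(U)|$. Then $f(\chi)=0$ unless $\chi$ is trivial on $p^\gamma\Lambda$, and $f(\chi)\le\beta$ unless $\chi$ is trivial. Hence $\sum_\chi f(\chi)^g\le1+R\beta^g\le1+\frac1{4n}$.

Take independent copies $U_\omega$ of $U$, and consider
$$S=\sum_{k=1}^g\sum_{\omega\in B_k}U_\omega b_\omega\in W/\theta W .$$
For each $k$, a character $\xi$ of $W/\theta W$ is determined by the characters $\xi_\omega(\lambda)=\xi(\lambda b_\omega)$ of $\Lambda$ with $\omega\in B_k$. Lemma \ref{amgm} gives $\sum_\xi|\mathbb E\xi(S)|<3/2$, so the nontrivial characters contribute less than $1/2$. By Fourier inversion, $S$ takes every value in $W/\theta W$. Choose the $U_\omega$ so that $S=-\sum_{\omega\in I}b_\omega$. Taking $y_\omega=1$ on $I$, $y_\omega^d=U_\omega$ on the $B_k$, and $y_\omega=0$ elsewhere gives the required approximate zero.
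\end{proof}

\begin{lemma}\label{largeq}
If $q\ge(4d)^4$, then $\Gamma_r^*(d,K)\ll rd\,L^3$.
\end{lemma}
\begin{proof}
Take $\Lambda=\OO_0$, and let $H$ be the group of $d$th powers of the $(q-1)$th roots of unity. This is also the group of their $m$th powers. Since $mp^{\gamma-1}\le2d$, Lemma \ref{weil} bounds the average of a nontrivial character over $H$ by $2d\sqrt q/(q-1)\le q^{-1/4}$. Apply Lemma \ref{fourier} with $\beta=q^{-1/4}$, $R=q^\gamma$ and $g=4\gamma+\lceil4\log_2(4n)\rceil\ll L$.
\end{proof}

The next lemma adapts Konyagin's estimate for Gauss sums modulo a prime \cite{Ko} to Galois rings. The use of linear recurrences and of Dobrowolski's work is his.

\begin{lemma}\label{gap}
There is an absolute constant $C_1$ with the following property. Let $\zeta\in\OO_0$ have prime order $\ell\ne p$, and put $\Lambda=\Z_p[\zeta]$ and $R=|\Lambda/p^\gamma\Lambda|$. Let $D\ge3$ be an integer with
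$$C_1(\log D)^3\log R\le D<\ell .$$
Then every nontrivial additive character $\chi$ of $\Lambda/p^\gamma\Lambda$ satisfies
$$\Big|\frac1\ell\sum_{j=0}^{\ell-1}\chi(\zeta^j)\Big|\le1-\frac1{32D\log D}.$$
\end{lemma}
\begin{proof}
Taking $C_1$ large, we have $2^{D-1}>R$. Since $\zeta-1$ is a unit, $\psi(x)=\chi((\zeta-1)x)$ is a nontrivial character. Write $\psi(\zeta^j)=\exp(2\pi i\beta_j)$, with $\beta_j$ rational and $|\beta_j|\le1/2$. (In this proof $\pi$ is the real number.) We claim that the squares of any $4D$ consecutive $\beta_j$ have sum at least $1/(32\log D)$. This suffices, because the mean of $\beta_j^2$ over a period is then at least $1/(128D\log D)$, while
$$\tfrac12|\chi(\zeta^j)+\chi(\zeta^{j+1})|=\cos(\pi\beta_j)\le1-4\beta_j^2 .$$

Suppose the claim fails. Replacing $\psi(x)$ by some $\psi(\zeta^{j_0}x)$, we may assume that it fails for $\beta_0,\ldots,\beta_{4D-1}$. Let $\epsilon(X)=\sum_{k<D}\epsilon_kX^k$ have independent uniform coefficients $\pm1$, and put
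$$S_j(\epsilon)=\sum_{k<D}\epsilon_k\beta_{j+k}\qquad(0\le j\le3D).$$
Call $\epsilon$ \textit{good} if $|S_j(\epsilon)|<1/2$ for all these $j$. By Hoeffding's inequality, $\epsilon$ fails to be good with probability at most $2(3D+1)D^{-4}\le1/D$. We have $\exp(2\pi iS_j(\epsilon))=\psi(\zeta^j\epsilon(\zeta))$. Hence for good $\epsilon$ the vector $(S_j(\epsilon))_j$ is determined by $\epsilon(\zeta)$ modulo $p^\gamma$, and takes at most $R$ values.

There are more than $R$ good polynomials, so two of them have the same vector. Half their difference is $\pm X^aF(X)$, where $F\in\Z[X]$ is monic, $F(0)\ne0$ and $a+\deg F<D$. Let polynomials act on sequences, with $X$ acting as the shift. On the range $D\le j\le3D$, the sequence $(\beta_j)$ then agrees with a two-sided rational sequence $\tilde\beta$ annihilated by $F$. Let $F_*$ be the monic generator of the annihilator of $\tilde\beta$ in $\Q[X]$. It divides $F$, so it has integer coefficients.

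We have $\psi(\zeta^jF_*(\zeta))=1$ for $D\le j\le2D$. These powers $\zeta^j$ span $\Lambda$ over $\Z_p$, since the rank of $\Lambda$ is at most $\log_2R<D$. As $\psi$ is nontrivial, $F_*(\zeta)$ is not a unit. Some monic irreducible factor $F_1\in\Z[X]$ of $F_*$ therefore vanishes at $\zeta$ modulo $p$. The reduction of $\zeta$ has order $\ell$, so a cyclotomic polynomial vanishing there has degree at least $\ell-1\ge D$. Thus a complex root $\alpha$ of $F_1$ is neither zero nor a root of unity.

The numbers $S_D(\epsilon),\ldots,S_{2D}(\epsilon)$ are $D+1$ consecutive terms of the sequence $\epsilon(X)\tilde\beta$. They determine that sequence, hence $\epsilon$ modulo $F_*$, and hence $\epsilon(\alpha)$. So $\epsilon(\alpha)$ takes at most $R$ values on the good polynomials. Conditioning on whether $\epsilon$ is good, we find that the entropy of $\epsilon(\alpha)$ is at most
$$\log2+\log R+\tfrac1D\log(2^D)\le3\log R .$$
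For large $C_1$ this contradicts Lemma \ref{entropy}.
\end{proof}

\section{Lemmas Regarding Short Sums of Powers}

Suppose that $t$ nonzero $d$th powers have sum zero. Then any $t$ disjoint sets of coefficients with equal sums can be combined into a zero. Erd\H os and S\'ark\"ozy \cite{ES} observed that sunflowers yield disjoint sets with equal sums. We need the sets to be spanning as well, and the following lemma arranges this. In this section $\Lambda=\OO_0$, so that $n=rd(\tau+1)$ and $|G|=q^{nN}$.

\begin{lemma}\label{select}
Let $0<z<1/2$, and put $\eta=\frac12\log(1+z)$ and $g=\lceil\eta^{-1}\log(4nq)\rceil$. Suppose that
\begin{equation}\label{enough}
s\ge\eta^{-1}n\log q+gn+1 .
\end{equation}
Then for every $N$ there are a set $E\subseteq\Omega$ with $|E|\ge N$, an element $b\in W(E)$, and a random subset $P'$ of $E^\circ$ such that:
\begin{enumerate}
\item $P'$ is always spanning, and $\sum_{\omega\in P'}b_\omega\equiv b\pmod{\theta W(E)}$;
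\item $\Pr(J\subseteq P')\le(2z)^{|J|}$ for every $J\subseteq E^\circ$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\sigma(P)=\sum_{\omega\in P}b_\omega$. For $E\subseteq\Omega$, define
$$Z(E)=\max_{b\in G}\sum_{\substack{P\subseteq E\\ \sigma(P)=b}}z^{|P|},\qquad
\Phi(E)=\log Z(E)-\eta|E|-\eta g\len W(E).$$
Splitting the sum according to $P\cap J$ gives
\begin{equation}\label{zlower}
Z(E)\le\exp(2\eta|J|)\,Z(E\setminus J)\qquad(J\subseteq E).
\end{equation}
In particular, $\Phi(E)\le\eta|E|$. On the other hand $Z(\Omega)\ge(1+z)^{sN}q^{-nN}$, so (\ref{enough}) gives $\Phi(\Omega)\ge\eta N$. Choose $E$ to maximize $\Phi$. Then $|E|\ge N$.

For $J\subseteq E$, the inequality $\Phi(E\setminus J)\le\Phi(E)$ reads
\begin{equation}\label{zupper}
\log\frac{Z(E\setminus J)}{Z(E)}\le-\eta|J|-\eta g\big(\len W(E)-\len W(E\setminus J)\big).
\end{equation}
Together, (\ref{zlower}) and (\ref{zupper}) show that $E$ is $g$-dense. Let $B_1,\ldots,B_g$ be the spanning sets given by Lemma \ref{bases}.

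Let $b$ attain the maximum in $Z(E)$. Choose $P\subseteq E$ with $\sigma(P)=b$ at random, with probability $z^{|P|}/Z(E)$. By (\ref{zupper}),
$$\Pr(P\cap J=\emptyset)\le\frac{Z(E\setminus J)}{Z(E)}\le\exp(-\eta|J|),$$
$$\Pr(J\subseteq P)\le z^{|J|}\,\frac{Z(E\setminus J)}{Z(E)}\le z^{|J|}.$$

For a linear functional $\xi$ on $V(E)$, let $J_\xi=\{\omega\in E:\xi(b_\omega)\ne0\}$. If $P$ is not spanning, then $P$ misses $J_\xi$ for some $\xi\ne0$. Apply Lemma \ref{amgm} with $\xi_\omega=\xi(b_\omega)\in\mathbb F_q$, $f(0)=1$, and $f(x)=\exp(-\eta)$ for $x\ne0$. Its hypothesis holds by the choice of $g$, and it gives
$$\sum_{\xi\ne0}\exp(-\eta|J_\xi|)<\frac12 .$$
So $P$ is spanning with probability greater than $1/2$. Condition on this event, and let $P'=P\cap E^\circ$. The first assertion holds because the discarded coefficients lie in $\theta W(E)$. For nonempty $J$ we have $\Pr(J\subseteq P')\le2z^{|J|}$, which gives the second.
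\end{proof}

\begin{lemma}\label{short}
If $0$ is a sum of $t\ge2$ nonzero $d$th powers in $K$, then
$$\Gamma_r^*(d,K)\ll t\,rd\,(\tau+1)^2\log^2(2rdqt).$$
\end{lemma}
\begin{proof}
Dividing by a term of least valuation, we may write $h_1^d+\cdots+h_t^d=0$ with $h_l\in\OO$ and $h_1=1$. For $s\ge2$, put
$$z=\frac1{4C_0\,t(\tau+1)\log s}.$$
The right side of (\ref{enough}) is then $\ll tn(\tau+1)\log(4nq)\log s$. Hence (\ref{enough}) holds for some $s$ of the size stated in the lemma. Fix such an $s$, and take $E$, $b$ and $P'$ from Lemma \ref{select}. Note that $|P'|\le|E^\circ|\le s$.

As in Bell, Chueluecha and Warnke \cite{BCW}, we use twice as many random classes as we need. Color the elements of $E^\circ$ independently and uniformly with $2t(\tau+1)$ colors. Each color has probability $C_0(2z)\log s$. By Lemma \ref{spread}, each color class contains a possible value of $P'$ with probability at least $1/2$. For some coloring, at least half of the classes do so. Thus $E^\circ$ has $t(\tau+1)$ disjoint spanning subsets, each with sum congruent to $b$ modulo $\theta W(E)$.

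Arrange these subsets in $\tau+1$ groups of $t$. For a group $P_1,\ldots,P_t$, set $y_\omega=h_l$ on $P_l$ and $y_\omega=0$ elsewhere. Since $h_l^d\in A$,
$$\sum_\omega y_\omega^db_\omega\equiv(h_1^d+\cdots+h_t^d)\,b=0\pmod{\theta AW(E)},$$
and $y_\omega=1$ on the spanning set $P_1$. We obtain $\tau+1$ approximate zeros with disjoint supports, and Lemma \ref{criterion} applies.
\end{proof}

\section{Completion of the Proofs}

We begin with the upper bounds in Theorems \ref{main} and \ref{level}. By Lemma \ref{largeq} we may assume that $q<(4d)^4$, so that $\log q\ll L$.

Take $t=s_d(K)+1$. By (\ref{levelbound}), $t\le p^\gamma\le2pd$, so $\log t\ll L$. Lemma \ref{short} now gives Theorem \ref{level}. Combining it with (\ref{levelbound}) gives the upper bound in the second part of Theorem \ref{main}.

Suppose next that $q-1\nmid d$. The $d$th powers of the $(q-1)$th roots of unity form a nontrivial group, which contains an element $\zeta$ of prime order $\ell\ne p$. Put $R=|\Z_p[\zeta]/p^\gamma\Z_p[\zeta]|$. Then $\log R\le\gamma\log q\ll L^2$, so there is an integer $D\ge3$ with
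$$C_1(\log D)^3\log R\le D\ll L^2\log^3(3L).$$
\begin{itemize}
\item If $\ell\le D$, apply Lemma \ref{short} to the relation $1+\zeta+\cdots+\zeta^{\ell-1}=0$. This gives $\Gamma_r^*(d,K)\ll rd\,L^4D$.
\item If $\ell>D$, then by Lemma \ref{gap} we may apply Lemma \ref{fourier} with $\Lambda=\Z_p[\zeta]$, $H=\langle\zeta\rangle$ and $g=\lceil32D\log D\cdot\log(4nR)\rceil$. Since $[\OO_0:\Lambda]\le\log_2q\ll L$, we have
$$n\log(4nR)=rd(\tau+1)\big([\OO_0:\Lambda]\log(4n)+\gamma\log q\big)\ll rd\,L^3 .$$
This gives $\Gamma_r^*(d,K)\ll rd\,L^4D\log D$.
\end{itemize}
In both cases $\Gamma_r^*(d,K)\ll rd\,L^7$.

We turn to the lower bounds. If a single form has no nontrivial zero, then neither does the system of $r$ copies of it in disjoint sets of variables. So it suffices to treat $r=1$. The nonzero terms of $\sum_{b=0}^{d-1}\pi^bx_b^d$ have distinct valuations, and therefore $\Gamma^*(d,K)>d$. This completes the first part of Theorem \ref{main}. For the second part we use the following forms.

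\begin{lemma}\label{lower}
Suppose that $q-1\mid d$. Let $\kappa$ be a positive integer such that either $\kappa=1$ or $\kappa p^\kappa e_p\le p^{\tau+2}$. Then there is an additive form of degree $d$ over $K$, in at least $(p^\kappa-1)d/(2\kappa-1)$ variables, with no nontrivial zero.
\end{lemma}
\begin{proof}
If $\kappa=1$, put $Q=1$. Otherwise put $Q=p^{\tau+2-\kappa}$, so that $Q\ge\kappa e_p$. In both cases $Q\mid d$, and $Q\nmid ae$ for $1\le a<\kappa$. Choosing residue classes greedily, we find a union $\mathcal B\subseteq\Z$ of at least $Q/(2\kappa-1)$ classes modulo $Q$ in which no two elements differ by $ae$ with $1\le a<\kappa$. Consider the form
$$\sum_{b\in\mathcal B,\ 0\le b<d}\pi^b\big(x_{b,1}^d+\cdots+x_{b,p^\kappa-1}^d\big).$$

At a nontrivial zero, each nonzero term equals $\pi^bu^d$ for some $b\in\mathcal B$ and some unit $u$, and each integer $b$ occurs fewer than $p^\kappa$ times. Let $b_0$ be the least that occurs, and let $c_{b_0}$ be the number of its occurrences.

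Since $q-1\mid d$, (\ref{units}) gives $u^d\in1+\nn$ for every unit $u$. Consider a generator $\mu(j,i)$ of $\nn$. If $j\ge\kappa-1$, it lies in $p^{\kappa-1}\pi\OO$. If $j\le\kappa-2$, it is $p^j$ times a positive power of $\pi^Q$. The equation therefore yields a congruence
$$\sum_{b\in\mathcal B,\ b\ge b_0}c_b\pi^b\equiv0\pmod{p^{\kappa-1}\pi^{b_0+1}\OO}$$
with finitely many nonzero $c_b\in\OO_0$. Since $0<c_{b_0}<p^\kappa$, the first term is not divisible by the modulus. Every term that is not divisible by the modulus has valuation $b+ae$ with $0\le a<\kappa$. By the choice of $\mathcal B$, these valuations are distinct. This is a contradiction.
\end{proof}

Take the largest $\kappa$ allowed in Lemma \ref{lower}. Then $1\le\kappa\le\tau+1$ and $(\kappa+1)p^{\kappa+1}e_p>p^{\tau+2}$. Hence
$$\Gamma^*(d,K)>\frac{p^\kappa d}{4\kappa}\ge\frac{d}{4(\tau+2)^2}\max\Big(p,\frac{p^{\tau+1}}{e_p}\Big),$$
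which finishes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{cor}]
We always have $\Gamma_r^*(d,\Q_p)>rd$. If $p-1\mid d$, and in particular if $q-1\mid d$, Theorem \ref{main} gives $\Gamma_r^*(d,\Q_p)\gg rd\,p^{\tau+1}L^{-2}$. These inequalities and the upper bounds of Theorem \ref{main} give the first two assertions.

Erd\H os and Wagstaff \cite{EW} proved that the upper density of the integers divisible by $p-1$ for some prime $p>y$ tends to $0$ as $y\to\infty$. For each fixed prime $p$, the integers $d$ with $p^{\tau+1}>\log d$ have density $0$. So $P(d)\le\log d$ for almost all $d$, and the third assertion follows from Theorem \ref{main}.
\end{proof}

Two examples show the limits of Theorem \ref{main}. First, the lower bound in its second part must depend on ramification. If $K$ contains a primitive $p^{\tau+1}$th root of unity, then the $p$th roots of unity are $d$th powers and $s_d(K)<p$. Theorem \ref{level} then gives $\Gamma_r^*(d,K)\ll rd\,p\,L^4$, which matches that lower bound up to a power of $L$.

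Second, the logarithm in its first part cannot be removed. Let $K=\Q_p$ with $p\ge5$, and let $d=(p-1)/2$. The $d$th powers modulo $p$ are $0$ and $\pm1$, so the classical form
$$\sum_{b=0}^{d-1}p^b\sum_{i=0}^{\lfloor\log_2p\rfloor-1}2^ix_{b,i}^d$$
in $d\lfloor\log_2p\rfloor$ variables has no nontrivial zero.

\end{document}
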